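# A Bieberbach theorem for Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group acting faithfully on a Calabi–Yau variety of irregularity zero has order bounded in terms of the dimension alone. Consequently, in each dimension only finitely many groups occur as fundamental groups of compact Ricci-flat Kähler manifolds, or as orbifold fundamental groups of klt Calabi–Yau pairs with standard coefficients. We also prove the conjecture of Gachet, Liu and Moraga on log canonical Calabi–Yau pairs, including its uniform bounds on index and rank.

## 1. Introduction

We work over $\mathbb C$, and boundaries are rational. A *$K$-trivial variety* is a normal projective variety $X$ with canonical singularities and $K_X\equiv0$, or equivalently $K_X\sim_{\mathbb Q}0$. Put $q(X)=h^1(X,\mathcal O_X)$. *Bounded* always means bounded by a constant depending only on the dimension.

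For a boundary $\Delta=\sum a_iD_i$, let $m_i\in\mathbb N\cup\{\infty\}$ be maximal with $1-1/m_i\le a_i$. The coefficients are *standard* if equality holds for all $i$. The group $\pi_1^{\rm orb}(X,\Delta)$ is the quotient of $\pi_1(X_{\rm reg}\setminus\operatorname{Supp}\Delta)$ by the $m_i$-th powers of the loops around those $D_i$ with $m_i<\infty$.

We say that $(X,\Delta)$ is *of Calabi–Yau type* if there is a projective generalized lc pair $(X,B,\mathbf M)$ with $B\ge\Delta$ and $K_X+B+\mathbf M_X\sim_{\mathbb Q}0$. This includes projective lc pairs with $-(K_X+\Delta)$ nef, and the pairs of finite absolute coregularity studied in [BF].

### Results

**Theorem A.** *Let $X$ be a $K$-trivial variety of dimension $n$. Every finite subgroup $G\subset\operatorname{Bir}(X)$ has a normal abelian subgroup that is generated by $2q(X)$ elements and has index at most a constant $c(n)$. In particular, if $q(X)=0$, then $|G|\le c(n)$.*

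**Theorem B.** *Fix $n$. Up to isomorphism, only finitely many groups occur as:*

1. *$\pi_1(X)$, for a compact Kähler $n$-fold $X$ with $c_1(X)=0$ in $H^2(X,\mathbb R)$;*
2. *$\pi_1^{\rm orb}(X,\Delta)$, for a projective klt pair of dimension $n$ with standard coefficients and $K_X+\Delta\equiv0$;*
3. *$\pi_1(W)$, for a smooth projective $n$-fold $W$ birational to a $K$-trivial variety.*

*In cases 1 and 2, the Beauville–Bogomolov decomposition is attained on a Galois cover of bounded degree.*

Given the existence of good minimal models announced in [O2], case 3 covers all smooth projective varieties of Kodaira dimension zero.

**Theorem C.** *Let $(X,\Delta)$ be an $n$-dimensional pair of Calabi–Yau type. Let $\Pi$ be either*

1. *a finite subgroup of $\operatorname{Bir}(X)$, or*
2. *$\pi_1^{\rm orb}(X,\Delta)$, where $(X,\Delta)$ is klt, or is lc with $-(K_X+\Delta)$ nef.*

*Then $\Pi$ has a normal subgroup of bounded index that is nilpotent of class at most two and is generated by $2n$ elements.*

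This proves [GLM, Conjecture 2]. The class and the number of generators are optimal, by the Heisenberg examples of [GLM] and by abelian varieties. Our constants are not explicit.

### Previous results

*Qualitative results.* The groups in Theorem B(1) are virtually abelian by the decomposition theorem [Bea]. Fu–Guo–Song–Wang [FGSW, Theorem 1.3] proved that $\pi_1(X_{\rm reg})$ is virtually abelian for projective klt $X$ with $K_X\equiv0$. Braun–Figueroa [BF, Theorem 2] extended this to $\pi_1^{\rm orb}$ of klt pairs of Calabi–Yau type. For projective lc pairs with $-(K_X+\Delta)$ nef, $\pi_1^{\rm orb}$ is virtually nilpotent by [TKE, Theorem 1.3], which leaves the bounds on index and rank open. For special varieties, see [O1] and [JL].

*Uniform results.* Bieberbach proved finiteness for flat manifolds. Finite groups acting faithfully on K3 surfaces have order at most 3840 [Kon]. Gachet–Liu–Moraga proved their conjecture for surfaces. Braun–Figueroa obtained solvable subgroups of bounded index in coregularity at most two. For compact manifolds of nonnegative Ricci curvature, Kapovitch–Wilking [KW] obtained nilpotent subgroups of bounded index, which does not bound the order of a finite fundamental group. Prokhorov–Shramov [PS] and Guld [Gul] proved statements like Theorems A and C(1), but with constants depending on $X$.

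To my knowledge, no bound was known even for the order of a finite fundamental group of a smooth Calabi–Yau threefold. Such a bound is predicted by Yau's finiteness conjecture. We do not prove or use boundedness of Calabi–Yau varieties.

### Method and credits

The main case is that of an abelian group $G$ and a variety $X$ with stable cotangent sheaf. We take an invariant big Weil divisor $L$ of *minimal degree* and use a Wronskian twice.

First, a Wronskian shows that invariant sections of $L$, and of $L\boxtimes L$ on $X\times X$, cannot vanish at a general point much more than their volumes predict. Otherwise its destabilizing flag would produce a smaller big divisor. Second, the Wronskian on $X\times X$ vanishes to high order along the graphs of all elements of $G$ simultaneously. For large $G$ these two facts are incompatible.

Differentiating in the parameter comes from [EKL], and [AI] compares multiplicities with volumes. The use of unstable tensors goes back to Bogomolov [Bog]. The idea of combining diagonal quotients with a determinant vanishing along graphs is one I recall, in a Frobenius version, from OpenAI's 2026 work on the index conjecture. I have not been able to check that attribution, and I claim no novelty for the index bound implied by Theorem B. Section 7 is a uniform, valuative version of the arguments of [PS] and [Gul].

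Theorems A, B(1) and C(1) use only published results. The other statements also use [FGSW], [BF] or [TKE], to know that the relevant fundamental groups are residually finite.

## 2. Tools

We write $\Omega_V$ for the sheaf of reflexive differentials. A Weil $\mathbb Q$-divisor is *big* if it is $\mathbb Q$-linearly equivalent to an ample divisor plus an effective one. It is *pseudoeffective* if its sum with every ample $\mathbb Q$-divisor is big.

### 2.1. Positivity of differentials

Campana–Păun [CP] proved the following. If $V'$ is a projective manifold and $K_{V'}$ is pseudoeffective, then every torsion-free quotient of $\Omega_{V'}^{\otimes j}$ has pseudoeffective determinant. We use two consequences.

**(P1)** If $V$ is $K$-trivial and $E$ is a subsheaf of a reflexive tensor power of $\Omega_V$, then $-c_1(E)$ is pseudoeffective. To see this, apply the theorem on a resolution and push forward.

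**(P2)** If $V'$ is as above and $\mathcal O(M)\to\Omega_{V'}^{\otimes j}$ is nonzero, then $jK_{V'}-M$ is pseudoeffective. Indeed, with $d=\dim V'$ we have $T_{V'}=\Omega_{V'}^{d-1}(-K_{V'})$. Dualizing therefore gives a nonzero map $\Omega_{V'}^{\otimes j(d-1)}\to\mathcal O(jK_{V'}-M)$.

### 2.2. Volumes

Let $V$ be $K$-trivial of dimension $d$, let $\Gamma\subset\operatorname{Aut}(V)$ be finite, and let $N$ be a big $\Gamma$-invariant integral Weil divisor. Put
$$W_k=H^0(V,kN)^\Gamma\subset\mathbb C(V),\qquad h_k=\dim W_k .$$

By [BCHM], applied on a small $\mathbb Q$-factorialization, $N$ has an ample model $\operatorname{Proj}\bigoplus_k H^0(V,kN)$. This is a birational contraction of $V$. It is again $K$-trivial, and $\Gamma$ acts on it. We always take the index $k$ sufficiently divisible. Then
$$h_k\sim \frac{v\,k^d}{d!},\qquad v=v(N,\Gamma):=\frac{\operatorname{vol}(N)}{|\Gamma|}.$$

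**Lemma 2.1.** *There is $v_0(d)>0$ such that $v(N,\Gamma)\ge v_0(d)$.*

*Proof.* The quotient $V/\Gamma$, with its branch divisor, is a klt Calabi–Yau pair with standard coefficients. By the global ACC [HMX, Theorem 1.5], these coefficients lie in a finite set depending only on $d$. Hence $eN$ is the pullback of a big integral divisor $N'$, for some bounded $e$.

After a small $\mathbb Q$-factorialization and an $N'$-MMP, we may assume that $N'$ is nef and big. Birkar [B2, Corollary 1.4] proved that a nef and big integral divisor on a klt Calabi–Yau pair with coefficients in a fixed DCC set has a bounded multiple $mN'$ defining a birational map. Thus $v\ge(em)^{-d}$. ∎

### 2.3. Kempf's flag

Let $\Omega$ be a $d$-dimensional vector space over a field $K$ of characteristic zero, and let $0\ne u\in\Omega^{\otimes D}$ with $D>0$. Given a basis $e_1,\dots,e_d$ of $\Omega\otimes\bar K$, the *weight* of a monomial tensor is the vector $\chi\in\mathbb Z^d$ counting the occurrences of each $e_i$.

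Let $\beta\in\mathbb Q^d$ be the point nearest the origin in the convex hull of the weights occurring in $u$. Choose the basis to maximize $|\beta|$, and order it so that $\beta_1\ge\dots\ge\beta_d$. Put
$$\beta_{d+1}=0,\qquad J=\{j<d:\beta_j>\beta_{j+1}\},\qquad E_j=\langle e_1,\dots,e_j\rangle .$$

**(K1)** The flag $(E_j)_{j\in J}$ is independent of the choices and is defined over $K$ [Kem]. Hence every semilinear automorphism of $\Omega$ preserving the line $Ku$ preserves this flag.

**(K2)** Let $P\subset GL_d$ be the stabilizer of the flag. It preserves the span $U_\beta$ of the monomials with $\langle\chi,\beta\rangle\ge|\beta|^2$, and $u\in U_\beta$. There is a homogeneous polynomial $\Phi$ on $U_\beta$ with rational coefficients, of some degree $q>0$ with $q\beta$ integral, such that $\Phi(u)\neq0$ and
$$\Phi(px)=\Phi(x)\prod_{j\in J\cup\{d\}}\det(p|_{E_j})^{q(\beta_j-\beta_{j+1})}\qquad(p\in P).$$

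For (K2), see [RR]. We recall the reason. The component of $u$ with $\langle\chi,\beta\rangle=|\beta|^2$ is semistable for the Levi subgroup of $P$, with linearization twisted by $-\beta$. Otherwise the Hilbert–Mumford criterion would give a basis with larger $|\beta|$. One takes for $\Phi$ a semi-invariant that does not vanish on this component.

## 3. Wronskians

Keep the notation of §2.2, with $d\ge2$. Put $K=\mathbb C(V)$ and $\Omega_K=\Omega_{K/\mathbb C}$. Choose a transcendence basis $z_1,\dots,z_d$, and write $\partial_i=\partial/\partial z_i$ and $t_i=dz_i$. Taylor expansion is the ring homomorphism
$$\tau:K\to K[[t_1,\dots,t_d]],\qquad \tau(f)=\sum_\alpha\frac{\partial^\alpha f}{\alpha!}\,t^\alpha .$$

Let $I_{k,m}\subset\operatorname{Sym}^m\Omega_K$ consist of the degree $m$ parts of those elements of the $K$-span of $\tau(W_k)$ that have order at least $m$. Its specialization at a general point $x$ is the space of degree $m$ initial forms at $x$ of elements of $W_k$. In particular, it does not depend on the coordinates, and $I_k=\bigoplus_mI_{k,m}$ has dimension $h_k$. Define
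$$\gamma=\gamma(N,\Gamma)=\sup\{m/k: I_{k,m}\ne0\},\qquad D_k=\sum_m m\dim I_{k,m}.$$

For very general $x$, the number $\gamma$ is the supremum of $\operatorname{mult}_x(f)/k$ over all $k$ and all $0\ne f\in W_k$. It is finite, and
$$D_k\le kh_k\gamma. \tag{1}$$

The spaces $I_{k,m}$ have three basic properties.

* **(a)** $I_{k,m}I_{k',m'}\subset I_{k+k',m+m'}$.
* **(b)** $\partial/\partial t_i$ maps $I_{k,m}$ into $I_{k,m-1}$.
* **(c)** $I_{k_0,1}=\Omega_K$ for some $k_0$.

Property (a) is clear. For (b), let $\partial_i$ act on the coefficients of power series. The derivation $\partial/\partial t_i-\partial_i$ kills $\tau(K)$, so it preserves the $K$-span of $\tau(W_k)$. It sends a series with initial form $Q$ of degree $m$ to $\partial Q/\partial t_i$ plus terms of degree at least $m$. Property (c) holds because some $W_{k_0}$ defines a generically finite map.

**Lemma 3.1.** *Fix $k$ and write $h=h_k$, $D=D_k$. There is a nonzero section*
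$$\mathcal W\in H^0\big(V_{\rm reg},\,\Omega^{\otimes D}(hkN)\big)$$
*with the following properties.*

1. *Its generic value spans the line $\bigotimes_m\det I_{k,m}$.*
2. *If a basis $f_1,\dots,f_h$ of $W_k$ vanishes, as sections, to orders at least $a_1,\dots,a_h$ along a smooth subvariety of $V_{\rm reg}$, then $\mathcal W$ vanishes there to order at least $\sum a_i-D$.*

*Proof.* Put $r_m=\dim I_{k,m}$. Filtering $W_k$ by order of vanishing at a general point $x$ gives an injection
$$\det W_k\longrightarrow\bigotimes_m\Lambda^{r_m}\big(\operatorname{Sym}^m\Omega_x\otimes\mathcal O(kN)_x\big)\subset\Omega_x^{\otimes D}\otimes\mathcal O(hkN)_x.$$
This defines a rational section $\mathcal W$, up to a constant, satisfying 1.

Take local coordinates and a trivialization of $\mathcal O(kN)$ near any smooth point. Up to constants, the components of $\mathcal W$ are the determinants
$$\det(\partial^{\alpha_i}f_j)_{1\le i,j\le h},$$
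where exactly $r_m$ of the multi-indices $\alpha_i$ have length $m$. Indeed, at a general point this matrix becomes block triangular in a basis adapted to the filtration.

These determinants have no poles, so $\mathcal W$ is regular. Since $\sum|\alpha_i|=D$, they also prove 2. ∎

**Lemma 3.2.** *If $m>(k+k_0)v^{1/d}$ is an integer, then $\Omega_K\otimes\bar K$ has a basis $e_1,\dots,e_d$ such that every element of $I_k$ has degree less than $m$ in $e_d$.*

*Proof.* Suppose that $I_{k,m}$ has no common zero on $\mathbb P^{d-1}_{\bar K}$. Then the linear system $I_{k,m}\cdot\Omega_K\subset I_{k+k_0,m+1}$ defines a closed embedding of $\mathbb P^{d-1}$. By Serre vanishing, its $\ell$-th power contains all forms of degree $\ell(m+1)$ for $\ell\gg0$.

By (a) and (b), $I_{\ell(k+k_0)}$ then contains all polynomials of degree at most $\ell(m+1)$. Comparing dimensions as $\ell\to\infty$ gives $v(k+k_0)^d\ge(m+1)^d$, a contradiction.

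So there is a common zero, and we choose the basis to make it $(0:\dots:0:1)$. If an element of $I_k\otimes\bar K$ had degree at least $m$ in $e_d$, differentiation would give an element of $I_{k,m}\otimes\bar K$ containing the monomial $e_d^m$. That element would not vanish at the common zero. ∎

**Proposition 3.3.** *Put $\eta=2^{-d-3}/d$, and suppose that $v^{1/d}<\eta\gamma$. Then there are a saturated subsheaf $0\ne E\subsetneq\Omega_V$ and a rational number $\lambda\ge\eta\gamma/d^2$ such that*
$$N+\lambda\,c_1(E)\ \text{ is pseudoeffective}.$$
*Moreover, $E$ is preserved by every automorphism of $V$ that preserves $N$ and normalizes $\Gamma$.*

*Proof.* Choose $0\ne Q\in I_{a,b}$ with $b/a>\gamma/2$, and put $k=2\ell a$, $h=h_k$, $D=D_k$. The subspace $Q^\ell I_{\ell a}\subset I_k$ lies in degrees at least $\ell b$, so $D\ge\ell b\,h_{\ell a}$. Since $h_{\ell a}/h_k\to2^{-d}$, for large $\ell$ we get
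$$D\ge2^{-d-2}\gamma kh,\qquad\text{that is,}\qquad D/d\ge2\eta\gamma kh .$$

For large $\ell$ there is also an integer $m$ with $(k+k_0)v^{1/d}<m\le\eta\gamma k$. In the basis given by Lemma 3.2, every weight $\chi$ of the generic value of $\mathcal W$ satisfies
$$\chi_d\le mh\le D/d-\eta\gamma kh .$$
So the convex hull of these weights has distance at least $\eta\gamma kh$ from $o=(D/d,\dots,D/d)$.

Apply §2.3 to this generic value. In every basis, the weights lie in the hyperplane $\sum\chi_i=D$, whose nearest point to the origin is $o$. Hence $|\beta-o|\ge\eta\gamma kh$. It follows that $\beta_1-\beta_d\ge\eta\gamma kh/d$, and that some $i<d$ satisfies
$$\lambda:=\frac{\beta_i-\beta_{i+1}}{kh}\ge\frac{\eta\gamma}{d^2}.$$

Kempf's flag extends to saturated subsheaves $E_j\subset\Omega_V$. They are subbundles on a smooth open set whose complement has codimension at least two. On that set, evaluate $\Phi$ on the coordinates of $\mathcal W$ in local frames adapted to the flag. By (K2), the results glue to a nonzero section of
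$$\mathcal O(qhkN)\otimes\bigotimes_{j\in J\cup\{d\}}(\det E_j)^{\otimes q(\beta_j-\beta_{j+1})}.$$

Every $-c_1(E_j)$ is pseudoeffective by (P1). Therefore $N+\lambda c_1(E_i)$ is pseudoeffective. Take $E=E_i$. The automorphisms in the statement preserve every $I_{k,m}$, so they preserve $E$ by (K1). ∎

## 4. A big divisor of minimal degree

Let $G\subset\operatorname{Aut}(X)$ be finite, and let $L$ be a big invariant divisor on $X$. Let $G$ act diagonally on $X\times X$, write $L\boxtimes L=p_1^*L+p_2^*L$, and put
$$\sigma=\operatorname{vol}(L)^{1/n},\qquad\gamma_1=\gamma(L,G),\qquad\gamma_2=\gamma(L\boxtimes L,G).$$

**Proposition 4.1.** *Let $X$ be $K$-trivial of dimension $n\ge2$, with $\Omega_X$ slope stable for some ample Cartier divisor $A$. For every finite $G\subset\operatorname{Aut}(X)$ there is a big $G$-invariant Weil divisor $L$ such that*
$$\gamma_1\le C\sigma|G|^{-1/n},\qquad\gamma_2\le C\sigma|G|^{-1/(2n)},$$
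*where $C$ depends only on $n$.*

*Proof.* Among the big $G$-invariant integral Weil divisors, choose $L$ minimizing the positive integer $\deg L=L\cdot A^{n-1}$. It has the following property.

$(*)$ *If $H$ is a $G$-invariant integral Weil divisor with $\deg H>0$, and $L-\lambda H$ is pseudoeffective, then $\lambda\le1$.*

Indeed, if $\lambda>1$, then $L-H=(1-\lambda^{-1})L+\lambda^{-1}(L-\lambda H)$ is big and has smaller degree.

We have $v(L,G)=\sigma^n/|G|$ and $v(L\boxtimes L,G)=\binom{2n}n\sigma^{2n}/|G|$. So we must bound $\gamma/v^{1/d}$ in two cases, with $d=n$ and $d=2n$. If $v^{1/d}\ge\eta\gamma$, we are done. Otherwise Proposition 3.3 gives $E$ and $\lambda$. We will show that $\lambda\le2$. Then $\gamma\le2d^2/\eta$, and Lemma 2.1 finishes the proof.

We will use that a $G$-linearized line bundle on $X_{\rm reg}$ has a nonzero invariant rational section, by Hilbert's Theorem 90. Its class is therefore represented by an invariant divisor.

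*The case $V=X$.* The class $-c_1(E)$ is represented by an invariant divisor. It has positive degree by stability. So $\lambda\le1$ by $(*)$.

*The case $V=X\times X$.* Write $\Omega_V=\Omega_1\oplus\Omega_2$. The subsheaf $E$ is preserved by $G$ and by the exchange of the factors.

Stability gives $H^0(\Omega_X)=0$, so a resolution $X'$ of $X$ has $q(X')=0$. Hence $\operatorname{Pic}(X'\times X')=\operatorname{Pic}(X')^{\oplus 2}$. Pushing forward and using the symmetry, we obtain
$$-c_1(E)\sim H\boxtimes H$$
for an integral Weil divisor $H$ on $X$. Restriction to general fibres shows that $L-\lambda H$ is pseudoeffective. Restricting the linearized line bundle $\det E$ to the diagonal of $X_{\rm reg}\times X_{\rm reg}$ shows that $2H$ is linearly equivalent to an invariant divisor. By $(*)$, it remains to prove that $\deg H>0$.

Restrict $E$ to a general fibre $X\times\{x\}$. This gives $E_x\subset\Omega_X\oplus\mathcal O_X^n$ with $c_1(E_x)=-H$. Suppose that $\deg E_x\ge0$. Both $E_x\cap\Omega_X$ and the image of $E_x$ in $\mathcal O_X^n$ have nonpositive degree, so both have degree zero.

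If $E_x\cap\Omega_X\ne0$, it has rank $n$ by stability. Then $\Omega_1\subset E$, and by symmetry $E=\Omega_V$, a contradiction.

Otherwise $E\cap\Omega_1=0$, and by symmetry $E\cap\Omega_2=0$. So the degree zero sheaf $E_x$ embeds in both $\mathcal O_X^n$ and $\Omega_X$. By stability it has rank $n$, and both embeddings are isomorphisms in codimension one. Thus $\Omega_X\cong\mathcal O_X^n$, contradicting stability since $n\ge2$. ∎

## 5. The diagonal inequality

**Lemma 5.1.** *Let $X$ be $K$-trivial of dimension $n\ge2$, let $G\subset\operatorname{Aut}(X)$ be finite, and let $L$ be an ample invariant $\mathbb Q$-Cartier divisor. Put $v=L^n/|G|$. For all sufficiently large and divisible $k$, and simultaneously for all $j\ge0$,*
$$\dim H^0\big(X_{\rm reg},\operatorname{Sym}^j\Omega\otimes\mathcal O(kL)\big)^G\le\binom{j+n-1}{n-1}\frac{2vk^n}{(n-1)!}.$$

*Proof.* Let $\pi:X\to X/G$ be the quotient. For large divisible $a$, let $C$ be the intersection of $n-1$ general divisors defined by sections in $H^0(X,aL)^G$. This is a smooth connected curve in $X_{\rm reg}$. It is the preimage of a general complete intersection curve $C_0\subset X/G$.

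We claim that $\Omega_X|_C$ is semistable of degree zero for suitable $a$. For $1\le r\le n$, put
$$\mathcal F_r=\big(\pi_*(\Omega_X^{\otimes r|G|})^{**}\big)^G .$$
By (P1), these sheaves have no subsheaves of positive degree. Apply the restriction theorem [Fle] to their Harder–Narasimhan factors. For suitable $a$, it shows that the sheaves $\mathcal F_r|_{C_0}$ have no subsheaves of positive degree either.

Suppose that the maximal destabilizing subbundle $F\subset\Omega_X|_C$ has positive degree, and let $r$ be its rank. It is $G$-invariant, and stabilizers act trivially on the fibres of
$$(\det F)^{\otimes|G|}\subset\Omega_X^{\otimes r|G|}|_C .$$
This line bundle therefore descends to a subsheaf of $\mathcal F_r|_{C_0}$ of positive degree. This contradiction proves the claim.

Fix $a$ and $C$. Every $\operatorname{Sym}^j\Omega_X|_C$ is now semistable of degree zero. Its rank is $R=\binom{j+n-1}{n-1}$. The conormal bundle of $C$ is equivariantly isomorphic to $\mathcal O_C(-aL)^{\oplus(n-1)}$. Filtering by order of vanishing along $C$, we bound the dimension in question by
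$$\sum_{i\ge0}\binom{i+n-2}{n-2}\dim H^0\big(C,\operatorname{Sym}^j\Omega_X\otimes\mathcal O((k-ia)L)\big)^G .$$

By semistability, the terms with $i>k/a$ vanish. In the other terms, a nonzero section has at most $kL\cdot C=ka^{n-1}v|G|$ zeros, counted with multiplicity. An invariant section is therefore determined by its jet of order $\lfloor ka^{n-1}v\rfloor$ at one point with trivial stabilizer. So the sum is at most
$$R\,(ka^{n-1}v+1)\binom{\lfloor k/a\rfloor+n-1}{n-1}.$$
The factor multiplying $R$ is independent of $j$ and is asymptotic to $vk^n/(n-1)!$. ∎

**Proposition 5.2.** *Let $X$ be $K$-trivial of dimension $n\ge2$, let $G\subset\operatorname{Aut}(X)$ be finite and abelian, and let $L$ be a big invariant Weil divisor. Then*
$$\sigma\le16(\gamma_1+n\gamma_2).$$

*Proof.* The three numbers are unchanged on passing to the ample model of $L$. So assume that $L$ is ample, and put $v=\sigma^n/|G|$. For large divisible $k$, consider
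$$W=H^0(X\times X,\,kL\boxtimes kL)^G,\qquad h=\dim W\sim\frac{\sigma^nv\,k^{2n}}{(n!)^2}.$$
Let $\mathcal W$ be its Wronskian from Lemma 3.1. By (1), its tensor degree satisfies $D\le hk\gamma_2$.

*Step 1: half of $W$ vanishes to high order on the diagonal.* Filter $W$ by order of vanishing along the diagonal. The $j$-th graded piece embeds in
$$H^0\big(X_{\rm reg},\operatorname{Sym}^j\Omega\otimes\mathcal O(2kL)\big)^G .$$
Put $t=\lceil k\sigma/8\rceil$. By Lemma 5.1, the sections of order at least $t$ have codimension at most
$$\binom{t+n-1}{n}\frac{2v(2k)^n}{(n-1)!}\ \sim\ \frac{2n}{4^n}\,h .$$
For large $k$, this is at most $h/2$. Fix such a $k$.

*Step 2: $\mathcal W$ vanishes on all graphs.* Let $g\in G$. Since $G$ is abelian, $\mathrm{id}\times g$ commutes with the diagonal action, and hence preserves $W$. It carries the diagonal to the graph of $g$. So Step 1 holds for each graph.

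Apply Lemma 3.1(2), using a separate adapted basis for each $g$. The single section $\mathcal W$ vanishes along every graph to order at least
$$b=\lceil hk\sigma/16\rceil-D .$$
If $b\le0$, then $\sigma\le16\gamma_2$ and we are done. Assume $b>0$.

*Step 3: restriction to a fibre.* Choose a very general $x\in X$. The restriction of $\mathcal W$ to $\{x\}\times X_{\rm reg}$ is nonzero, and there $\Omega_{X\times X}$ restricts to $\mathcal O^n\oplus\Omega_X$. A suitable component is thus a nonzero section of $\Omega_X^{\otimes j}(hkL)$, with $j\le D$. It vanishes to order at least $b$ at every point of the orbit $Gx$.

Let $\mu:X'\to X$ resolve the singularities and blow up $Gx$. Let $E$ be the exceptional divisor over $Gx$. The section gives a nonzero map
$$\mathcal O_{X'}(-hk\mu^*L+bE-F)\longrightarrow\Omega_{X'}^{\otimes j},$$
where $F$ lies over $\operatorname{Sing}X$. Up to divisors over $\operatorname{Sing}X$, we have $K_{X'}\sim_{\mathbb Q}(n-1)E$. By (P2), the divisor
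$$hk\mu^*L-\big(b-(n-1)j\big)E+F'$$
is pseudoeffective for some $F'$ lying over $\operatorname{Sing}X$.

Add $\delta\mu^*L$, with $\delta>0$ rational, and push forward. We obtain an effective divisor $\Theta\sim_{\mathbb Q}(hk+\delta)L$ with multiplicity at least $b-(n-1)D$ at every point of $Gx$.

Take a section defining a multiple of $\Theta$ and multiply its $G$-translates. The product is an invariant section, and its multiplicity at $x$ shows that
$$\gamma_1\ge\frac{b-(n-1)D}{hk+\delta}.$$
Letting $\delta\to0$ gives $\gamma_1\ge\sigma/16-nD/(hk)\ge\sigma/16-n\gamma_2$. ∎

**Theorem 5.3.** *Let $X$ be $K$-trivial of dimension $n\ge2$, with $\Omega_X$ stable for some polarization. Then the finite subgroups of $\operatorname{Aut}(X)$ have order bounded in terms of $n$.*

*Proof.* If $G$ is abelian, Propositions 4.1 and 5.2 give
$$1\le16\,C\,(n+1)\,|G|^{-1/(2n)} .$$
So finite abelian subgroups have order at most a constant $c$ depending only on $n$.

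For arbitrary finite $G$, every prime dividing $|G|$ is then at most $c$. A maximal normal abelian subgroup of a Sylow subgroup $P$ is its own centralizer in $P$. Hence $|P|\le c\cdot c!$. ∎

## 6. Proofs of Theorems A and B

We use the singular decomposition theorem [HP], [GGK] in the following form. Every $K$-trivial variety has a quasi-étale cover $A\times\prod_{j=1}^lY_j$, where $A$ is an abelian variety and each $Y_j$ is $K$-trivial of dimension at least two. Moreover, every connected quasi-étale cover of $Y_j$ has stable tangent sheaf.

**Proposition 6.1.** *Let $X$ be $K$-trivial and let $G\subset\operatorname{Aut}(X)$ be finite. There is a quasi-étale cover $\tilde X=A\times Y\to X$, Galois over $X/G$ with group $\tilde G$, such that:*

1. *$A=\operatorname{Aut}^0(\tilde X)$ is an abelian variety, $Y$ is $K$-trivial, and $\pi_1(Y_{\rm reg})$ has no nontrivial finite quotient;*
2. *the normal subgroup $\Lambda=\tilde G\cap A$ has bounded index in $\tilde G$.*

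*Proof.* Start with a cover as above. By Theorem 5.3, the Galois quasi-étale covers of $Y_j$ have bounded degree. Replace $Y_j$ by one of maximal degree. Then $\pi_1((Y_j)_{\rm reg})$ has no nontrivial finite quotient.

Put $Y=\prod Y_j$. Every connected quasi-étale cover of $A\times Y$ now has the form $A'\times Y$. The Galois closure of $A\times Y\to X/G$ is a compositum of quasi-étale covers of $X$, so it has this form. Call it $\tilde X$, and rename its abelian factor $A$.

Stability gives $H^0(T_{Y_j})=H^0(\Omega_{Y_j})=0$ and $\operatorname{End}(T_{Y_j})=\mathbb C$. Therefore $\operatorname{Aut}^0(\tilde X)=A$ and
$$\operatorname{End}(T_{\tilde X})=M_{\dim A}(\mathbb C)\times\mathbb C^l .$$
The group $\tilde G$ permutes the simple factors of this algebra. So a subgroup of index at most $n!$ preserves the tangent sheaf of each factor of $\tilde X$, and hence acts by product automorphisms.

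The image of this subgroup in each $\operatorname{Aut}(Y_j)$ is bounded by Theorem 5.3. Its image in $GL(H_1(A,\mathbb Z))$ is bounded by Minkowski's theorem. The common kernel lies in $\Lambda$. ∎

### Proof of Theorem A

We first make the action biregular. Choose a smooth projective model $W$ of $X$ on which $G$ acts. The quotient $W/G$, with its branch divisor, is a klt pair of numerical Kodaira dimension zero. By [Gon], it has a minimal model $(Z,\Delta_Z)$ with $K_Z+\Delta_Z\sim_{\mathbb Q}0$.

Let $X_1$ be the normalization of $Z$ in $\mathbb C(X)$. Since $W/G\dashrightarrow Z$ extracts no divisors, $K_{X_1}$ is the pullback of $K_Z+\Delta_Z$. So $K_{X_1}\sim_{\mathbb Q}0$. A nonzero pluricanonical form on $W$ is regular on all smooth models, and it trivializes a multiple of $K_{X_1}$. Hence $X_1$ is canonical. As $q(X_1)=q(X)$, we may replace $X$ by $X_1$.

Apply Proposition 6.1, and let $H=\operatorname{Gal}(\tilde X/X)$, so that $G=\tilde G/H$. Dividing $\tilde X$ by $\Lambda\cap H$, we may assume that $\Lambda\cap H=1$. Then $H$ has bounded order. Since both subgroups are normal, $H$ commutes with $\Lambda$.

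The group $H$ acts on $A$ by conjugation. The image of the endomorphism $\sum_{h\in H}h$ of $A$ is an abelian variety of dimension
$$\dim(\operatorname{Lie}A)^H=\dim H^1(\tilde X,\mathcal O)^H=q(X).$$
It contains $|H|\cdot\Lambda$. Thus $|H|\cdot\Lambda$ is generated by $2q(X)$ elements. It is normal in $\tilde G$ and has index at most $|H|^{2n}$ in $\Lambda$. Its image in $G$ is the required subgroup. ∎

### Proof of Theorem B

Only finitely many groups contain a normal subgroup $\mathbb Z^r$ of bounded rank and bounded index. Indeed, there are finitely many possible quotients $Q$. For each there are finitely many $Q$-lattices of rank $r$, by the Jordan–Zassenhaus theorem. Finally, each $H^2(Q,\mathbb Z^r)$ is finite.

*Case 2.* We have $K_X+\Delta\sim_{\mathbb Q}0$ by [Gon]. The log index-one cover $X_1\to X$ is cyclic and ramifies exactly as prescribed by $\Delta$. The variety $X_1$ is $K$-trivial; see [BF, §4].

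Apply Proposition 6.1 to $X_1$ and the cyclic group. This gives a Galois orbifold cover $(A/\Lambda)\times Y\to X$ of bounded degree. By [FGSW], the group $\pi_1(Y_{\rm reg})$ is residually finite, so it is trivial. Hence $\pi_1(A/\Lambda)$ is a normal lattice of bounded index in $\pi_1^{\rm orb}(X,\Delta)$.

*Case 3.* Let $X$ be a $K$-trivial model of $W$. Then $\pi_1(W)=\pi_1(X)$ by [Tak]. By case 2, $\Pi=\pi_1(X_{\rm reg})$ belongs to a finite list. It acts properly on the simply connected space $\mathbb C^{\dim A}\times Y$, with quotient $X$.

By [Arm], $\pi_1(X)$ is the quotient of $\Pi$ by the subgroup generated by the elements having a fixed point. These elements have finite order. A finitely generated virtually abelian group has only finitely many conjugacy classes of elements of finite order. So only finitely many quotients arise.

*Case 1.* By [Bea], $X$ has a finite étale Galois cover $A\times\prod Y_j$. Here $A$ is a complex torus, and each $Y_j$ is simply connected with holonomy $SU(m)$, $m\ge3$, or $Sp(m)$. The tangent bundles of the $Y_j$ are stable, and the factors of the first kind are projective.

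We check that a finite group $G$ acting faithfully on a hyperkähler factor $Y$ has bounded order. Choose an invariant Kähler class. Its Ricci-flat metric is $G$-invariant.

If $G$ acts nontrivially on $H^{2,0}(Y)$, then $H^2(Y,\mathbb R)^G$ is a rational subspace of type $(1,1)$ containing a Kähler class. So $Y$ is projective.

Otherwise, $G$ preserves every complex structure in the twistor sphere. Choose a rational class $\ell$ of positive Beauville–Bogomolov square. Choose the complex structure whose Kähler class is proportional to the projection of $\ell$ onto the span of the three Kähler forms. Then $\ell$ has type $(1,1)$, and this complex structure is projective by [Huy].

In both cases Theorem 5.3 applies. The last two paragraphs of the proof of Proposition 6.1 now show that the translations $\Lambda$ have bounded index in the deck group. So $(A/\Lambda)\times\prod Y_j\to X$ is Galois of bounded degree, and we conclude as in case 2. ∎

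## 7. Proof of Theorem C

**Lemma 7.1.** *If $(X,\Delta)$ is of Calabi–Yau type, then the base $T$ of the maximal rationally connected (MRC) fibration of a resolution of $X$ is birational to a $K$-trivial variety, possibly a point.*

*Proof.* Take a $\mathbb Q$-factorial dlt model of $(X,B,\mathbf M)$, and then a terminalization of the underlying klt variety. The crepant boundary remains effective. So we may assume that $X$ is terminal and $\mathbb Q$-factorial, and $-K_X$ is pseudoeffective.

If $K_X$ is also pseudoeffective, then $X$ is $K$-trivial and we are done. Otherwise, a $K_X$-MMP ends with a Mori fibre space. Its base is of Calabi–Yau type by the generalized canonical bundle formula [Fil, Theorem 1.4], and has the same MRC base as $X$. Conclude by induction on the dimension. ∎

**Lemma 7.2.** *Let $F$ be a terminal Fano variety of dimension $e\le n$ over a field $E\supset\mathbb C$. Let a finite group $G$ act compatibly on $F$ and $E$, fixing $\mathbb C$. Then $E(F)$ has a valuation, trivial on $E$, whose $G$-orbit is bounded and whose residue field has bounded degree over $E$.*

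*Proof.* We may assume that $G$ acts faithfully on $E(F)$. Terminal Fano varieties of given dimension form a bounded family [B1]. So for some bounded $m$, the space $V=H^0(F,-mK_F)$ has bounded dimension and embeds $F$ with bounded degree. The group $G$ acts semilinearly on $V$.

The kernel $B$ of the action on $E$ embeds in $GL(V)$. By Jordan's theorem and [CD], it has a characteristic abelian subgroup $B_0$ of bounded index. The group $G$ permutes the eigenspaces $V_\chi$ of $B_0$. Replace $G$ by the bounded index subgroup preserving each of them, and $B$ by its intersection with this subgroup.

Put $b=[B:B_0]$, $d_\chi=\dim V_\chi$, and
$$U_\chi=\operatorname{Sym}^{d_\chi}V_\chi\otimes(\det V_\chi)^{-1}.$$
The group $B_0$ acts trivially on $U_\chi$. The forms in $(\operatorname{Sym}^bU_\chi)^B$ have no nontrivial common zero, since they include the products of the $b$ translates of each linear form. By Galois descent, this space has a basis of $G$-invariant elements.

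Multiplying out gives forms in $\operatorname{Sym}^{bd_\chi}V_\chi$ with no nontrivial common zero, each spanning a $G$-stable $E$-line. Do this for every $\chi$, and raise all the forms to a common bounded degree. Together they define a finite morphism on $F$.

Among their ratios we can therefore choose a transcendence basis $y_1,\dots,y_e$ of $E(F)$ over $E$. It satisfies $g(y_i)\in E^*y_i$ for all $g\in G$. By Bézout's theorem, $[E(F):E(y)]$ is bounded.

The lexicographic monomial valuation on $E(y)$ is $G$-invariant and has residue field $E$. It has boundedly many extensions to $E(F)$, each of bounded residue degree. Take any of them. ∎

### Finite groups

Let $G\subset\operatorname{Bir}(X)$ be finite. It acts birationally on the MRC base $T$. Repeated equivariant resolution and equivariant MMP over $T$, as in [PS], give a tower of $G$-stable fields
$$\mathbb C(X)=E_0\supset E_1\supset\dots\supset E_l=\mathbb C(T),\qquad l\le n,$$
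in which every step is as in Lemma 7.2.

Compose the valuations given by that lemma. At each stage the next valuation must be extended to a residue field of bounded degree, which can be done in boundedly many ways. We obtain a valuation $w$ of $\mathbb C(X)$, trivial on $\mathbb C(T)$, with two properties. Its stabilizer $G_1$ has bounded index in $G$, and its residue field $R$ has bounded degree over $\mathbb C(T)$.

The value group $\Sigma$ is torsion-free of rational rank at most $n-\dim T$. The group $G_1$ acts trivially on $\Sigma$, since it is finite and preserves the order. Let $I$ be the kernel of the action of $G_1$ on $R$. For $g\in I$, define
$$\chi_g\big(w(f)\big)=\text{the residue of }g(f)/f .$$
This gives a homomorphism $I\to\operatorname{Hom}(\Sigma,R^*)$. The values of $\chi_g$ are roots of unity, so they lie in $\mathbb C^*$. The homomorphism is injective, because a nontrivial $g$ has an eigenfunction with eigenvalue different from $1$.

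Since $G_1$ fixes both $\Sigma$ and $\mathbb C^*$, we have $\chi_{hgh^{-1}}=\chi_g$ for all $h\in G_1$. Hence $I$ is central in $G_1$. Being dual to a finite quotient of $\Sigma$, it is generated by $n-\dim T$ elements.

The kernel $B$ of $Q=G_1/I\to\operatorname{Bir}(T)$ has order at most $[R:\mathbb C(T)]$. By Lemma 7.1 and Theorem A, after shrinking $G_1$ by a bounded index, $Q/B$ is abelian and generated by $2\dim T$ elements.

The centralizer $Q_1$ of $B$ has bounded index in $Q$. Its commutators lie in the central subgroup $B\cap Q_1$, so its $|B|$-th powers are central. Choose $2\dim T$ elements of $Q_1$ generating its image in $Q/B$. Their $|B|$-th powers generate an abelian subgroup of bounded index in $Q$.

The preimage $H\subset G_1$ of this subgroup is nilpotent of class at most two. It has a subnormal series with at most
$$(n-\dim T)+2\dim T\le2n$$
cyclic factors. So every subgroup of $H$ is generated by $2n$ elements. The normal core of $H$ in $G$ proves part 1.

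### Fundamental groups

Let $\Pi=\pi_1^{\rm orb}(X,\Delta)$. It is finitely generated. By [BF, Theorem 2] or [TKE, Theorem 1.3], it is virtually nilpotent, and hence residually finite.

A finite quotient of $\Pi$ is the Galois group of a finite cover $X'\to X$. Its ramification index along $D_i$ is at most $m_i$, and it has no other divisorial ramification. The crepant pullback of $(X,B,\mathbf M)$ therefore has effective boundary. So $(X',0)$ is of Calabi–Yau type, and part 1 applies to every finite quotient of $\Pi$.

Choose a decreasing cofinal sequence of normal subgroups $N_i\subset\Pi$ of finite index. Let $H_i\subset\Pi$ be the preimage of the subgroup of $\Pi/N_i$ given by part 1. Since $\Pi$ has only finitely many subgroups of any given index, we may assume that all the $H_i$ equal one normal subgroup $H$ of bounded index.

As $\bigcap N_i=1$, the group $H$ is nilpotent of class at most two. Every finite quotient of $H$ is generated by $2n$ elements. Hence so is its finitely generated abelianization. Lifts of generators of the abelianization generate a nilpotent group, so $H$ is generated by $2n$ elements. ∎
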